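# Sharp shift embedding and the uniform Rokhlin property for solvable groups and groups of subexponential growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every free minimal action of an infinite virtually solvable group, or of an infinite finitely generated group of subexponential growth, has the uniform Rokhlin property and comparison. The same holds for amenable wreath products, amenable weakly branch groups, and direct products of two infinite amenable groups. For these groups we obtain the sharp embedding theorem for cubical shifts, the equivalence of mean dimension zero with the small boundary property, and $\mathcal Z$-stability of the crossed product in mean dimension zero. We also prove that every action of a group of locally subexponential growth on a compact Hausdorff space has dynamical comparison.

## 1. Introduction

Shi and Zhang [SZ] extended a mean dimension theorem from $\mathbb Z$ to all amenable groups by tiling the group. The central theorems of the subject require tilings of the orbits that depend continuously on the point. These are Lindenstrauss's embedding theorem and his characterization of mean dimension zero [L]. We construct such tilings for a large class of groups.

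### Definitions

Let a countable amenable group $G$ act on a compact space $X$. Outside Theorem B and Section 2, $G$ is infinite and $X$ is metrizable.

A set $V\subset X$ is **$T$-free**, for a finite $T\subset G$, if the sets $tV$, $t\in T$, are pairwise disjoint. An open set $U$ is **sweeping** if $GU=X$. The action has the **marker property** if there is a $T$-free sweeping set for every finite $T$. Free minimal actions and their extensions have this property.

For $A$ closed and $U$ open, write $A\prec U$ if $A$ has a finite open cover $(O_j)$ and there are $g_j\in G$ such that the sets $g_jO_j$ are pairwise disjoint subsets of $U$. The action has **comparison** if $A\prec U$ whenever $\mu(A)<\mu(U)$ for every invariant Radon probability measure $\mu$.

A **castle** is a finite family $(T_i,V_i)$ of finite *shapes* $T_i\subset G$ and open *bases* $V_i$, whose *levels* $tV_i$, $t\in T_i$, are pairwise disjoint. Its *remainder* is $X\setminus\bigcup_iT_iV_i$. The action has Niu's **uniform Rokhlin property (URP)** if there are castles with arbitrarily left-invariant shapes whose remainders have arbitrarily small measure, uniformly over invariant measures. **URPC** means URP together with comparison.

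### Previous results

Consider free actions with the marker property.

- Mean dimension zero is equivalent to the small boundary property for $\mathbb Z$ by Lindenstrauss [L], and for $\mathbb Z^d$ by Gutman, Lindenstrauss and Tsukamoto [GLT].
- The sharp embedding theorem is due to Gutman and Tsukamoto for minimal $\mathbb Z$-actions [GT], and to Gutman, Qiao and Tsukamoto for $\mathbb Z^d$ [GQT].
- Naryshkin [N2] deduced the sharp embedding theorem from URPC. He proved URPC for abelian groups and, more generally, for FC groups (those with finite conjugacy classes). He asked what happens when there is an infinite conjugacy class, and suspected that the marker property would no longer suffice.

For other groups, URPC has required additional hypotheses on the action. Glasner and Liu [GL] recently proved it for all free amenable actions on finite-dimensional spaces. The question for general free minimal actions is recorded as open in [GuL]. To my knowledge it was open even for the Heisenberg group.

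Comparison was known for amenable actions on zero-dimensional spaces, by Downarowicz and Zhang [DZ] for locally subexponential growth and by [GL] in general. On arbitrary compact metrizable spaces it was known for minimal actions of groups of polynomial growth [N1].

### New results

**Theorem A.** *Let $G$ be a countable amenable group that contains either*

1. *two infinite subnormal subgroups, possibly equal, that commute elementwise, or*
2. *an infinite finitely generated subnormal subgroup of subexponential growth.*

*Then every free action of $G$ with the marker property has URPC. In particular, every free minimal action of $G$ has URPC.*

There is no assumption on the dimension or mean dimension of $X$. In Section 7 we check that the theorem covers the following infinite amenable groups:

- virtually solvable groups, hence all finitely generated amenable linear groups;
- finitely generated groups of subexponential growth;
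- FC groups;
- direct products of two infinite groups;
- wreath products $A\wr\Lambda$ with $A$ nontrivial and $\Lambda$ infinite;
- weakly branch groups.

**Theorem B.** *Let $G$ be a countable group whose finitely generated subgroups have subexponential growth. Every action of $G$ on a compact Hausdorff space has comparison.*

Theorem B assumes neither freeness nor minimality. For arbitrary amenable groups, our method gives the following.

**Theorem C.** *A free minimal action of a countably infinite amenable group has URPC if no point is proximal to another point of its own orbit. In particular, free minimal distal actions have URPC.*

**Corollary D.** *Let $G\curvearrowright X$ be an action as in Theorem A or Theorem C.*

1. *If $\operatorname{mdim}(X)<m/2$, then $X$ embeds equivariantly in $([0,1]^m)^G$. The orbit map of a generic $f\in C(X,[0,1]^m)$ is such an embedding.*
2. *Mean dimension zero, the small boundary property and almost finiteness are equivalent.*
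3. *If the action is minimal, then $C(X)\rtimes G$ has stable rank one and radius of comparison at most $\operatorname{mdim}(X)/2$. It is $\mathcal Z$-stable if $\operatorname{mdim}(X)=0$.*
4. *Let $\mathcal M(X)$ be the induced system on probability measures. If $h_{\rm top}(X)=0$, then $X\times\mathcal M(X)$ embeds in $[0,1]^G$. Otherwise it embeds in no cubical shift.*

The constant $1/2$ is optimal already for $\mathbb Z$ [LT], and freeness alone does not suffice for the embedding theorem [DL]. I do not settle the problem for all amenable groups. For example, Theorem A says nothing about simple amenable groups of exponential growth.

### Method and credit

We study factors generated by functions with small support. Such factors have partitions with small boundaries, but for nonabelian $G$ they need not be free. The main work is to remove the fixed points of a given group element while keeping the supports small.

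Several ingredients adapt known ideas.

- The staggered thresholds of Lemma 3.3 are the Kolmogorov–Ostrand device; compare [M].
- Lemma 3.4 uses Lindenstrauss's stopping-time function [L].
- Bounding the number of colours before applying a local tiling rule follows [N2].
- Passing up from a normal subgroup is analogous to [N3].
- Lemma 6.1 uses the random $\varepsilon$-net argument [HW].
- Theorem B combines Perron's method with the descending prices familiar from assignment problems. Its final growth contradiction is as in [DZ].

Theorems A and C use two external results.

**(E1)** ([GL, Corollary 7.1], with [K, Theorem 10.2].) For a free action of a countably infinite amenable group on a zero-dimensional compact metrizable space, there are clopen castles with empty remainder and arbitrarily invariant shapes.

**(E2)** ([N2, Theorem 3.20].) A free action with the marker property has URPC if, for every sweeping $U$, there are castles with arbitrarily invariant shapes and remainder $R\prec U$.

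We also use a standard fact, proved by taking limits of Følner averages.

**(F)** If $\psi$ is continuous and $\mu(\psi)>0$ for all invariant $\mu$, then $\sum_{t\in T}\psi(tx)>0$ for all $x$ and all sufficiently left-invariant finite sets $T$.

## 2. Proof of Theorem B

Let $A$ be closed and $B$ open, with $\mu(A)<\mu(B)$ for every invariant $\mu$. Points near $A$ will bid for points of $B$. We distort the bids by a free group of homeomorphisms, which makes ties scarce.

### Step 1: a Hall inequality

For each invariant $\mu$ there are continuous $a,u:X\to[0,1]$ with $a=1$ near $A$, $u=0$ off $B$, and $\mu(a)<\mu(u)$. The set of invariant measures is compact. Taking a finite minimum of the functions $a$ and a finite maximum of the functions $u$, we get one pair and an $\varepsilon>0$ such that $\mu(u-a)>\varepsilon$ for all invariant $\mu$.

Let $A'\supset A$ be an open set on which $a=1$. By (F), there is a nonempty finite $\Phi\subset G$ such that
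$$|\{t\in\Phi:tx\in B\}|\ge(1+\varepsilon)\,|\{t\in\Phi:tx\in A'\}|\qquad(x\in X).$$

Put $F=\Phi\Phi^{-1}$. Let $S\subset G$ be finite with $Sx\subset A'$. Apply the inequality at the points $cx$, $c\in\Phi^{-1}S$, and sum. The sets $\Phi c$ lie in $FS$. They cover each element of $S$ exactly $|\Phi|$ times, and every element of $G$ at most $|\Phi|$ times. Hence
$$|\{t\in FS:tx\in B\}|\ge(1+\varepsilon)|S|. \tag{2.1}$$

### Step 2: the distortions

The free group on generators $\xi_g$, $g\in F$, acts on $[0,\infty)$ by increasing homeomorphisms so that every positive number has cyclic stabilizer.

To see this, embed the free group in $\mathrm{PSL}_2(\mathbb R)$. Its point stabilizers on the projective line are solvable and free, hence cyclic. Lift the generators to the universal cover $\mathbb R$, which can only shrink stabilizers. Then conjugate by the exponential map and fix $0$.

### Step 3: descending bids

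For a function $b:X\to[0,\infty)$ and $g\in F$, let $W_g(b)$ be the set of $x$ such that $b(x)>0$, $gx\in B$, and
$$\xi_g(b(x))>\xi_{g'}\big(b(g'^{-1}gx)\big)\qquad\text{for all }g'\in F\setminus\{g\}.$$
The sets $gW_g(b)$ are pairwise disjoint subsets of $B$, and they are open if $b$ is continuous. So it suffices to find a continuous $b$ with $A\subset\bigcup_gW_g(b)$. Observe that
$$b'\le b,\quad b'(x)=b(x),\quad x\in W_g(b)\quad\Longrightarrow\quad x\in W_g(b'). \tag{2.2}$$

Fix a continuous $b_0:X\to[0,1]$ equal to $1$ on $A$ and to $0$ off $A'$. Let $\mathcal B$ be the set of continuous $b$ such that
$$0\le b\le b_0\qquad\text{and}\qquad\{b<b_0\}\subset\bigcup_gW_g(b).$$
Then $b_0\in\mathcal B$, and (2.2) shows that $\mathcal B$ is closed under finite minima. Let $\beta$ be the pointwise infimum of $\mathcal B$.

*We claim that every $W_g(\beta)$ is empty.* Suppose $x\in W_g(\beta)$. Choose $0<\lambda<\beta(x)$ with $\xi_g(\lambda)>\xi_{g'}(\beta(g'^{-1}gx))$ for all $g'\ne g$. Since $\mathcal B$ is closed under finite minima, there are $b\in\mathcal B$ and an open set $O\ni x$ such that $gO\subset B$ and
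$$\xi_g(\lambda)>\xi_{g'}\big(b(g'^{-1}gz)\big)\qquad(z\in O,\ g'\neq g).$$

Take a continuous $\psi:X\to[0,1]$ with $\psi(x)=1$ and $\psi=0$ off $O$. Put
$$b'=b-\psi\max(b-\lambda,0).$$
If $b'(z)<b(z)$, then $z\in O$ and $b'(z)\ge\lambda$, so $z\in W_g(b')$. At all other points (2.2) applies. Thus $b'\in\mathcal B$. But $b'(x)=\lambda<\beta(x)$, a contradiction.

### Step 4: the infimum is zero

Suppose $\beta(x)>0$, and put
$$P=\{s\in G:\beta(sx)>0\},\qquad Q=\{t\in FP:tx\in B\}.$$
Then $e\in P$ and $Px\subset A'$.

For $t\in Q$, the maximum of $\xi_g(\beta(g^{-1}tx))$ over $g\in F$ is positive. By Step 3 it is attained at two distinct elements $g,g'$. Choose such a pair, and regard $t$ as an edge joining $s=g^{-1}t$ to $s'=g'^{-1}t$. This defines a loopless multigraph with vertex set $P$ and edge set $Q$.

Label the passage from $s$ to $s'$ along $t$ by $\xi_{g'}^{-1}\xi_g$. This element sends $\beta(sx)$ to $\beta(s'x)$. Distinct edges at a vertex $s$ have the form $gs$ with distinct $g$. Therefore the labels along a non-backtracking path multiply to a reduced word. It follows that the fundamental group of the graph at $s$ embeds in the stabilizer of $\beta(sx)$, which is cyclic. Consequently, **every finite subgraph has at most as many edges as vertices.**

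For finite $S\subset P$, the edges in $FS\cap Q$ have their endpoints in $F^{-1}FS\cap P$. Together with (2.1), this gives
$$|F^{-1}FS\cap P|\ge|FS\cap Q|\ge(1+\varepsilon)|S|.$$
Iterating from $S=\{e\}$ gives $|(F^{-1}F)^n|\ge(1+\varepsilon)^n$. This contradicts the subexponential growth of $\langle F\rangle$.

Hence $\beta=0$, and the open sets $\{b<1\}$, $b\in\mathcal B$, cover $A$. A finite minimum gives $b\in\mathcal B$ with $b<b_0$ on $A$. Then $A\subset\bigcup_gW_g(b)$, so $A\prec B$. ∎

## 3. Factors generated by functions with small support

In Sections 3–6, $G$ is any countably infinite amenable group acting freely on $X$ with the marker property.

**Lemma 3.1.**

(a) *If $A\prec U$, the same holds for every translate of $A$, every closed subset of $A$, and some closed neighbourhood of $A$.*

(b) *If $A\prec V$ and $\overline V\prec U$, then $A\prec U$.*

(c) *If $A_i\prec U_i$ for finitely many disjoint open sets $U_i\subset U$, then $\bigcup_iA_i\prec U$. In particular, $\bigcup_ig_iA_i\prec U$ for finitely many disjoint closed sets $A_i\subset U$ and any $g_i\in G$.*

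(d) *For every sweeping $U$ and every $k$, there are disjoint sweeping sets $U_1,\dots,U_k\subset U$ and a sweeping $V$ with $\overline V\prec U_i$ for all $i$.*

*Proof.* Parts (a)–(c) follow directly from the definition.

For (d), choose a finite $L$ with $L^{-1}U=X$, and elements $g_1,\dots,g_k$ such that the sets $Lg_i$ are disjoint. Let $W$ be a $\bigcup_iLg_i$-free sweeping set. The sets $U_i=U\cap Lg_iW$ are disjoint and sweeping.

Next choose a finite $L'$ with $L'^{-1}U_i=X$ for all $i$, and an $L'$-free sweeping set $V'$. By compactness there is a sweeping $V$ with $\overline V\subset V'$. The sets $V'\cap g^{-1}U_i$, $g\in L'$, show that $\overline V\prec U_i$. ∎

In the situation of (d) we write $kV\ll U$. Then any union of $k$ closed sets, each $\prec V$, is $\prec U$.

A **probe** is a continuous map $f=(f_1,\dots,f_n):X\to[0,1]^n$. We write $f\prec U$ if there are disjoint open sets $U_i\subset U$ with $\operatorname{supp}f_i\prec U_i$. A probe defines a factor map
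$$\pi_f:X\to Y_f\subset([0,1]^n)^G,\qquad\pi_f(x)=(f(gx))_{g\in G},$$
where shifts act by $(ty)_g=y_{gt}$. Put
$$\operatorname{Fix}_f(h)=\{x:\pi_f(hx)=\pi_f(x)\}.$$

Call $h\ne e$ **detectable** if for every sweeping $U$ there is a probe $f\prec U$ with $\operatorname{Fix}_f(h)=\emptyset$.

Concatenating probes intersects their fixed sets. By Lemma 3.1(d), a single probe $f\prec U$ therefore works for any finite set of detectable elements.

**Lemma 3.2.** *Let $D\subset G\setminus\{e\}$ be finite and $U$ sweeping. There is a sweeping $V$ such that, for every closed $S\prec V$, some probe $f\prec U$ satisfies $S\cap\operatorname{Fix}_f(h)=\emptyset$ for all $h\in D$.*

*Consequently, $h\neq e$ is detectable if for every sweeping $U$ there is a probe $f\prec U$ with $\operatorname{Fix}_f(h)\prec U$.*

*Proof.* By freeness, $X$ has an open cover $O_1,\dots,O_n$ with $hO_i\cap O_i=\emptyset$ for all $h\in D$. Let $(\omega_i)$ be a subordinate partition of unity, and take $nV\ll U$.

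Given $S\prec V$, choose a continuous $\phi:X\to[0,1]$ with $\phi=1$ on $S$ and $\operatorname{supp}\phi\prec V$. Put $f_i=\phi\omega_i$. Then $f\prec U$. For each $x\in S$ there is an $i$ with $f_i(x)>0=f_i(hx)$ for all $h\in D$.

For the last assertion, take disjoint sweeping $U_1,U_2\subset U$, and let $V$ correspond to $\{h\}$ and $U_2$. By the second half of the proof of Lemma 3.1(d), there is a sweeping $W$ with $\overline W\prec U_1$ and $\overline W\prec V$. Choose $f\prec W$ with $\operatorname{Fix}_f(h)\prec W$. Then $f\prec U_1$. Concatenate $f$ with the probe given by the first assertion for $S=\operatorname{Fix}_f(h)$. ∎

For closed $B\subset Y_f$, write $B\prec V$ when $\pi_f^{-1}B\prec V$. By compactness, Lemma 3.1(a) remains valid in $Y_f$. We fix a compatible metric $d$ on $Y_f$.

**Lemma 3.3.** *Let $f\prec V$, and let $\mathcal O$ be an open cover of $Y_f$. There are a finite-valued function $c$ on $Y_f$ and a closed set $B\prec V$ such that each fibre of $c$ lies in a member of $\mathcal O$, and $c$ is locally constant off $B$.*

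*Proof.* Choose a large finite $D\subset G$ and pairwise disjoint, sufficiently dense finite sets $\Theta_g\subset(0,1)$, $g\in D$. Partition $Y_f$ into boxes by cutting each coordinate $(g,i)$, $g\in D$, at the points of $\Theta_g$. By compactness, we can arrange that each box lies in a member of $\mathcal O$.

Let $c$ record the box, and let $B$ be the union of the cuts. Then
$$\pi_f^{-1}B=\bigcup_i\bigcup_{g\in D}g^{-1}f_i^{-1}(\Theta_g).$$
For fixed $i$, the sets $f_i^{-1}(\Theta_g)$ are disjoint closed subsets of $\{f_i>0\}$. Lemma 3.1(b),(c) gives $B\prec V$. ∎

The number of values of $c$ is uncontrolled. The next lemma gives a fixed number of colours.

**Lemma 3.4.** *Let $f\prec V$ and $h\in G$. Let $K\subset Y_f$ be compact and contain no fixed point of $h$. There are a map $\kappa:Y_f\to\{1,\dots,9\}$ and a union $B$ of three closed sets, each $\prec V$, such that $\kappa$ is locally constant off $B$ and $\kappa(hy)\ne\kappa(y)$ for $y\in K\setminus B$.*

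*Proof.* Apply Lemma 3.3 to a fine cover. This gives $c:Y_f\to\{1,\dots,q\}$, locally constant off a closed set $B_0\prec V$, with $c(hy)\ne c(y)$ on $K$. Choose an open $O\supset B_0$ with $\overline O\prec V$. The sets
$$P_\pm=\{y:\ y,hy\notin O,\ \ \pm(c(hy)-c(y))>0\}$$
are compact, and $\bigcap_{j=0}^{q-1}h^{-j}P_\pm=\emptyset$.

We can therefore choose continuous $\rho_\pm:Y_f\to[0,1]$, equal to $1$ on $P_\pm$, with $\prod_{j=0}^{q-1}\rho_\pm\circ h^j=0$. The finite sums
$$n_\pm=\sum_{k\ge1}\prod_{j=0}^{k-1}\rho_\pm\circ h^j$$
satisfy $n_\pm=\rho_\pm\cdot(1+n_\pm\circ h)$.

Consider the continuous map $\theta=(n_+,n_-):Y_f\to(\mathbb R/2\mathbb Z)^2$, with the maximum metric on the torus. For $y\in P_+\cup P_-$, the points $\theta(y)$ and $\theta(hy)$ are at distance $1$.

Cover the torus by nine open sets of diameter less than $1$. Apply Lemma 3.3 to their preimages, obtaining a partition with exceptional set $B_1\prec V$. Let $\kappa$ colour each piece by one of the nine sets containing its image. Then $B=B_1\cup\overline O\cup h^{-1}\overline O$ has the required properties. ∎

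## 4. Castles

Suppose a group has a fixed finite symmetric generating set $\Lambda$. A subset is *connected* if it is connected in the graph with edges $\{t,st\}$, $s\in\Lambda$.

**Lemma 4.1.** *Let a countable group $H$ act on a zero-dimensional compact metrizable space $\Omega$, with all orbits of size at least $L$. Then there is a clopen castle with empty remainder whose shapes have at least $L$ elements. If $H$ is finitely generated, the shapes can be taken connected.*

*Proof.* Every point has a $T$-free clopen neighbourhood for some $T$ with $|T|=L$. In the finitely generated case, we can choose $T$ connected by adding one element at a time.

Take a finite cover by such sets $W_i$, with shapes $T_i$, and define
$$V_i=W_i\setminus T_i^{-1}\bigcup_{j<i}T_jV_j.$$
This is a clopen castle, and the union $Q$ of its levels meets every orbit.

Given $s\in H$, enlarge the shape at $v\in V_i$ to
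$$T_i\cup\{st:t\in T_i,\ stv\notin Q\}.$$
The new shape is a locally constant function of $v$. Splitting the bases accordingly gives a clopen castle with union $Q\cup sQ$.

Finitely many translates of $Q$ cover $\Omega$, so finitely many such steps exhaust $\Omega$. In the finitely generated case we use only $s\in\Lambda$, which preserves connectedness. ∎

Let $H\le G$ and let $\Sigma$ be a finite set. Any map $\kappa:X\to\Sigma$ gives an $H$-equivariant map $\hat\kappa(x)=(\kappa(sx))_{s\in H}$ into $\Sigma^H$.

**Lemma 4.2.** *Let $Q_0\subset\Sigma^H$ be clopen. Suppose that the subshift $\Omega=\{z:Hz\subset Q_0\}$ has a clopen castle with shapes $T_i$ and empty remainder. Then there is a finite $D\subset H$ with the following property.*

*Let $B\subset X$ be closed. Let $\kappa:X\to\Sigma$ be locally constant off $B$, with $\hat\kappa(X\setminus B)\subset Q_0$. Then $X$ has a castle with shapes $T_i$ and remainder contained in $D^{-1}B$.*

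*Proof.* Extend the bases to clopen sets $W_i\subset\Sigma^H$, keeping the levels disjoint. By compactness there is a finite $D$ such that $Dz\subset Q_0$ implies $z\in\bigcup_iT_iW_i$. Enlarge $D$ so that every level depends only on the coordinates in $D$.

Put $V_i=\operatorname{int}\hat\kappa^{-1}(W_i)$. If $Dx\cap B=\emptyset$, then $\hat\kappa$ maps a neighbourhood of $x$ into a single level $tW_i$. Hence $x\in tV_i$. ∎

The point of the lemma is that $D$ is fixed before $\kappa$ and $B$ are chosen.

**Proposition 4.3.** *Let $H\le G$ be infinite, and suppose all its nontrivial elements are detectable. For every sweeping $U$, there are castles with remainder $\prec U$ whose shapes are arbitrarily invariant subsets of $H$.*

*In particular, if all nontrivial elements of $G$ are detectable, the action has URPC.*

*Proof.* For $h\in H\setminus\{e\}$, consider the nonempty subshift
$$\Omega_h=\{z\in\{1,\dots,9\}^H:\ z_{hs}\ne z_s\text{ for all }s\in H\}.$$
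The action of $H$ on $\prod_{h\ne e}\Omega_h$ is free. By (E1), it has a clopen castle with empty remainder and shapes as invariant as desired. Its bases depend on finitely many factors. So the castle descends to $\Omega=\prod_{h\in E}\Omega_h$ for some finite $E$.

Put $\Sigma=\{1,\dots,9\}^E$. Let $Q_0$ be the set of $z\in\Sigma^H$ such that $z_h$ and $z_e$ differ in their $h$-component for every $h\in E$. Then $\Omega=\{z:Hz\subset Q_0\}$. Let $D$ be given by Lemma 4.2.

Choose $V$ with $3|E||D|\,V\ll U$, and a probe $f\prec V$ with $\operatorname{Fix}_f(h)=\emptyset$ for all $h\in E$. Lemma 3.4, with $K=Y_f$, gives $\kappa_h$ and $B_h$ for each $h\in E$. Apply Lemma 4.2 to
$$\kappa=(\kappa_h\circ\pi_f)_{h\in E},\qquad B=\bigcup_{h\in E}\pi_f^{-1}B_h.$$
The remainder lies in a union of $3|E||D|$ closed sets, each $\prec V$. So it is $\prec U$.

The last assertion follows from (E2). ∎

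We will use the following observation. If $O$ is an open neighbourhood of the remainder of a castle $(T_i,V_i)$, there are compact sets $C_i\subset V_i$ with
$$X=O\cup\bigcup_iT_iC_i. \tag{4.1}$$
This holds because each set $tV_i\setminus O$ is compact.

## 5. Moving along a subnormal series

A subgroup $H\le G$ **has small sections** if for every sweeping $U$ there is a closed $S\prec U$ with $HS=X$. The group $G$ has small sections, by shrinking $U$. Here "sweeping" and $\prec$ still refer to the whole group $G$.

If $H$ has small sections and $U$ is sweeping, then thickening such an $S$ gives an open set $V$, a continuous $u:X\to[0,1]$, and a finite $M\subset H$ such that
$$\overline V\prec U,\qquad u=0\text{ off }V,\qquad\sum_{m\in M}u(m^{-1}x)\ge1\quad(x\in X). \tag{5.1}$$

**Lemma 5.1.** *If $h\ne e$ commutes with a subgroup $H$ that has small sections, then $h$ is detectable.*

*Proof.* Given a sweeping $U$, Lemma 3.2 gives a probe $f\prec U$ such that $\operatorname{Fix}_f(h)$ misses a set $S$ with $HS=X$. The set $\operatorname{Fix}_f(h)$ is $H$-invariant, so it is empty. ∎

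**Lemma 5.2.** *Let $H$ have small sections, and let $N\lhd H$ be infinite. For every $L$ and every sweeping $U$, there is a probe $f\prec U$ such that all $N$-orbits in $Y_f$ have at least $L$ points.*

*Proof.* Choose $F\subset N$ with $|F|=L$. Apply Lemma 3.2 to $F^{-1}F\setminus\{e\}$ and a set $S$ with $HS=X$. The $N$-orbits of points of $\pi_f(S)$ then have at least $L$ points. By normality, the size of the $N$-orbit is constant along $H$-orbits. ∎

**Proposition 5.3 (going down).** *If $H$ has small sections, so does every infinite normal subgroup $N$ of $H$.*

*Proof.* Let $U$ be sweeping, and take disjoint sweeping $U_1,U_2\subset U$. Choose $V$, $u$ and $M=\{m_1,\dots,m_k\}\subset H$ as in (5.1) for $U_1$. Choose $kV'\ll U_2$, and put $L=2k^2$.

*Tiling the $N$-orbits that avoid a small set.* Take $f\prec V'$ from Lemma 5.2. By compactness there is $\delta>0$ such that every $N$-orbit in $Y_f$ contains $L$ points at pairwise distances greater than $\delta$. Apply Lemma 3.3 to a cover by sets of diameter less than $\delta$, obtaining $c$ and $B$. Choose an open $O\supset\pi_f^{-1}B$ with $\overline O\prec V'$.

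On the compact $N$-invariant set $X_0=X\setminus NO$, the map
$$x\mapsto\big(c(\pi_f(nx))\big)_{n\in N}$$
is continuous. Its image is a subshift whose orbits all have at least $L$ points. Pulling back the castle of Lemma 4.1, we partition $X_0$ by a relatively clopen castle $(T_i,W_i)$, with $T_i\subset N$ and $|T_i|\ge L$.

*Dividing $V$ inside the tiles.* Order each $T_i$. For $1\le j\le k$, put
$$P_j=\bigcup_i\Big\{tz:\ z\in W_i,\ t\in T_i,\ u(tz)>0,\ \ 2j-2<\sum_{s\in T_i,\,s\le t}u(sz)<2j\Big\}.$$
These are disjoint subsets of $V$, relatively open in $X_0$. The partial sums have increments at most $1$. So a tile $T_iz$ with $\sum_{t\in T_i}u(tz)\ge2k$ meets every $P_j$.

Let $x$ belong to the compact $N$-invariant set $X_1=X\setminus NMO$. Since $NM=MN$, each $m_j^{-1}x$ lies in $X_0$. Take an $N$-invariant probability measure $\mu$ on $\overline{Nx}$. The measure $\mu_j=(m_j^{-1})_*\mu$ is $N$-invariant and is supported on $\overline{Nm_j^{-1}x}\subset X_0$.

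By (5.1), some $j$ satisfies $\mu_j(u)\ge1/k$. Integrating over the castle, we find a tile $T_iz\subset\overline{Nm_j^{-1}x}$ on which the sum of $u$ is at least $|T_i|/k\ge2k$. This tile meets $P_j$. Since $P_j$ is relatively open, the orbit $Nm_j^{-1}x$ itself meets $P_j$. Equivalently, $Nx$ meets $m_jP_j$.

By compactness of $X_1$, there are compact sets $S_j\subset P_j$ such that $\bigcup_jm_jS_j$ meets every $N$-orbit in $X_1$. Then
$$S=M\overline O\cup\bigcup_jm_jS_j$$
satisfies $NS=X$. We have $M\overline O\prec U_2$, and $\bigcup_jm_jS_j\prec V$ by Lemma 3.1(c). Hence $S\prec U$. ∎

**Proposition 5.4 (going up).** *Let $N\lhd H\le G$. Suppose that $N$ is infinite and has small sections, and that all its nontrivial elements are detectable. Then all nontrivial elements of $H$ are detectable.*

*Proof.* We first prove the following claim.

> For every sweeping $U$ there is an $L$ such that $A\prec U$ whenever $A$ is closed and $F$-free for some $F\subset N$ with $|F|=L$.

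Take disjoint sweeping $U_1,U_2\subset U$. Choose $V$, $u$ and $M\subset N$ as in (5.1) for $U_1$, and put $L=3|M|$.

Given $A$ and $F$, choose a continuous $a:X\to[0,1]$ that equals $1$ on $A$ and has $F$-free support. Every $N$-invariant probability measure satisfies $\mu(a)\le1/L$ and $\mu(u)\ge3/L$. By (F) and Proposition 4.3, there is a castle $(T_i,V_i)$ with remainder $R\prec U_2$ such that
$$2\sum_{t\in T_i}a(tx)<\sum_{t\in T_i}u(tx)\qquad(x\in X).$$

Order each $T_i$. For $t,t'\in T_i$, let $O^i_{t,t'}$ be the open set of $x\in V_i$ such that $u(t'x)>0$ and
$$2\sum_{s<t}a(sx)<\sum_{s\le t'}u(sx)<2\sum_{s\le t}a(sx).$$
If $tx\in A$, the interval between the outer terms has length $2$, so $x\in O^i_{t,t'}$ for some $t'$. Thus the sets $tO^i_{t,t'}$ cover $A\setminus R$. The sets $t'O^i_{t,t'}$ are pairwise disjoint subsets of $V$.

Choose an open $O\supset R$ with $\overline O\prec U_2$. Then $A\setminus O\prec V$, and so $A\prec U$. This proves the claim.

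Now let $h\in H\setminus\{e\}$, and let $C$ be the centralizer of $h$ in $N$.

*Case 1: $C$ is infinite.* We show that $C$ has small sections, so that Lemma 5.1 applies. Given a sweeping $U$, take disjoint sweeping $U_1,U_2\subset U$. Let $L$ be given by the claim for $U_1$, and choose $F\subset C$ with $|F|=L$.

Proposition 4.3, applied to $C$, gives a castle with remainder $\prec U_2$ in which each shape $T_i\subset C$ contains a translate $Ft_i$. Choose $O$ and $C_i$ as in (4.1), with $\overline O\prec U_2$. The compact set $\bigcup_it_iC_i$ is $F$-free, hence $\prec U_1$. Its union with $\overline O$ meets every $C$-orbit and is $\prec U$.

*Case 2: $C$ is finite.* Given a sweeping $U$, let $L$ be given by the claim. Choose $F\subset N$ consisting of $L$ elements from distinct left cosets of $C$. For $n\in F^{-1}F\setminus\{e\}$, the commutator $n^{-1}hnh^{-1}$ is a nontrivial element of $N$. Choose $f\prec U$ such that none of these commutators has a fixed point in $Y_f$.

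If both $x$ and $nx$ belonged to $\operatorname{Fix}_f(h)$, then $h$ and $n^{-1}hn$ would both fix $\pi_f(x)$. So would the commutator, which is impossible. Therefore $\operatorname{Fix}_f(h)$ is $F$-free, and hence $\prec U$. By Lemma 3.2, $h$ is detectable. ∎

## 6. Subgroups of subexponential growth

Let $N\le G$ be infinite, finitely generated and of subexponential growth. Fix $h\in N\setminus\{e\}$ and a finite symmetric generating set $\Lambda$ of $N$ containing $e$ and $h$.

The centralizer of $h$ may now be of no use. Instead we show that it suffices to remove fixed points on a small proportion of a connected tile. For a finite $T\subset N$ and a subgroup $\Gamma\le N$, put
$$T_\Gamma=\{t\in T:t^{-1}ht\in\Gamma\}.$$
If $\Gamma$ is the stabilizer of a point $y$, then $T_\Gamma$ is the set of $t\in T$ such that $h$ fixes $ty$.

**Lemma 6.1.** *For every $\varepsilon\in(0,1)$ there is an $L$ with the following property. Every finite connected $T\subset N$ with $|T|\ge L$ has a subset $T'$ with $|T'|\le\varepsilon|T|$ such that, for every subgroup $\Gamma\le N$,*
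$$T_\Gamma\cap T'=\emptyset\quad\Longrightarrow\quad|T_\Gamma|\le\varepsilon|T|.$$

*Proof.* Put $m=|T|$ and $\gamma_t=t^{-1}ht$. Call $J\subset T$ *irredundant* if no $\gamma_t$, $t\in J$, lies in the subgroup generated by the elements $\gamma_s$, $s\in J\setminus\{t\}$.

Traversing a spanning tree gives a closed walk of length at most $2m$ through $T$, starting at some $t_0$. Order $T$ by first visit. For $t_1<\dots<t_r$, we have
$$t_0\gamma_{t_1}\cdots\gamma_{t_r}t_0^{-1}=(t_0t_1^{-1})\,h\,(t_1t_2^{-1})\,h\cdots h\,(t_rt_0^{-1})\in\Lambda^{3m}.$$
Distinct subsets of an irredundant set give distinct ordered products, since an equality could be solved for one generator in terms of the others. Thus every irredundant set has size at most
$$r_m=\log_2|\Lambda^{3m}|=o(m).$$

Given $\Gamma$, take a minimal $J\subset T_\Gamma$ such that $\Gamma'=\langle\gamma_t:t\in J\rangle$ equals $\langle\gamma_t:t\in T_\Gamma\rangle$. Then $J$ is irredundant, and $T_\Gamma=T_{\Gamma'}$. So the number of distinct sets $T_\Gamma$ is at most
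$$\sum_{j\le r_m}\binom mj=\exp(o(m)),$$
uniformly in $T$.

Choose $\lfloor\varepsilon m\rfloor$ independent uniform elements of $T$. They miss a given set of size greater than $\varepsilon m$ with probability at most $(1-\varepsilon)^{\lfloor\varepsilon m\rfloor}$. For large $m$, the union bound gives the required $T'$. ∎

**Proposition 6.2.** *If $N$ has small sections, then $h$ is detectable.*

*Proof.*

*Step 1. For every sweeping $U$ there is $\varepsilon>0$ such that a closed set $A$ is $\prec U$ whenever $\mu(A)\le\varepsilon$ for all $N$-invariant probability measures $\mu$.*

Take $V$ and $M\subset N$ as in (5.1). Then $\mu(V)\ge1/|M|$ for all such $\mu$. If $\varepsilon<1/|M|$, Theorem B for the action of $N$ gives $A\prec V$. Hence $A\prec U$.

*Step 2. For every $L$ and every sweeping $U$, there is a castle with remainder $\prec U$ whose shapes are connected subsets of $N$ of size at least $L$.*

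Put $E=\Lambda^L$, $E'=EE^{-1}\setminus\{e\}$ and $\Sigma=\{1,\dots,9\}^{E'}$. Let $Q_0\subset\Sigma^N$ be the set of configurations taking at least $L$ values on $E$. All orbits of the subshift $\{z:Nz\subset Q_0\}$ have at least $L$ points. Lemma 4.1 partitions it by a clopen castle with connected shapes of size at least $L$. Let $D$ be given by Lemma 4.2, and choose $V$ with
$$3|E'||E||D|\,V\ll U.$$

By Lemma 5.2 with $H=N$, there is a probe $f\prec V$ such that all $N$-orbits in $Y_f$ have at least $L$ points. Then $|Ey|\ge L$ for every $y\in Y_f$. By compactness there is $\delta>0$ such that each $Ey$ contains $L$ points at pairwise distances at least $\delta$.

For $g\in E'$, apply Lemma 3.4 to $g$ and the compact set $\{y:d(y,gy)\ge\delta\}$, obtaining $\kappa_g$ and $B_g$. If $Ey$ misses every $B_g$, then $(\kappa_g)_{g\in E'}$ takes distinct values at the $L$ separated points of $Ey$. So Lemma 4.2 applies to
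$$\kappa=(\kappa_g\circ\pi_f)_{g\in E'},\qquad B=E^{-1}\bigcup_{g\in E'}\pi_f^{-1}B_g.$$
The resulting remainder is $\prec U$ by the choice of $V$.

*Step 3. Conclusion.*

Let $U$ be sweeping, and take disjoint sweeping $U_1,U_2\subset U$. Let $V$ be given by Lemma 3.2 for $\{h\}$ and $U$. Choose $\varepsilon\in(0,1)$ satisfying Step 1 for both $V$ and $U_1$. Choose $L$ by Lemma 6.1.

Step 2 gives a castle with connected shapes $T_i$ of size at least $L$ and remainder $\prec U_2$. Take $O$ and $C_i$ as in (4.1), with $\overline O\prec U_2$. Let $T_i'\subset T_i$ be given by Lemma 6.1.

The compact set $S=\bigcup_iT_i'C_i$ has measure at most $\varepsilon$ for every $N$-invariant probability measure. Hence $S\prec V$, and there is a probe $f\prec U$ with $S\cap\operatorname{Fix}_f(h)=\emptyset$.

For $x\in C_i$, apply Lemma 6.1 to the stabilizer of $\pi_f(x)$ in $N$. It shows that at most $\varepsilon|T_i|$ points of $T_ix$ lie in $\operatorname{Fix}_f(h)$. Therefore the compact set
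$$\operatorname{Fix}_f(h)\cap\bigcup_iT_iC_i$$
has measure at most $\varepsilon$ for every $N$-invariant probability measure, and so it is $\prec U_1$. The rest of $\operatorname{Fix}_f(h)$ lies in $\overline O$. Thus $\operatorname{Fix}_f(h)\prec U$, and Lemma 3.2 shows that $h$ is detectable. ∎

## 7. Proofs of the main results

**Proof of Theorem A.** The group $G$ has small sections. By Proposition 5.3, so does every infinite subnormal subgroup.

We next find an infinite subnormal subgroup $N$ whose nontrivial elements are all detectable. In case (1), take either of the two commuting subgroups and apply Lemma 5.1 with the other. In case (2), apply Proposition 6.2.

Now apply Proposition 5.4 successively along a subnormal series from $N$ to $G$. It shows that every nontrivial element of $G$ is detectable. Proposition 4.3 gives URPC. ∎

**Proof of Theorem C.** Fix a compatible metric $\rho$ on $X$, an element $h\ne e$, and a nonempty open set $U$. The space $X$ has no isolated points. So there are nonzero continuous functions $f_k:X\to[0,1]$ supported in pairwise disjoint open sets $U_k\subset U$ whose diameters tend to $0$.

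Given $x$, the hypothesis provides a $k$ with
$$\operatorname{diam}U_k<\inf_{g\in G}\rho(gx,ghx).$$
By minimality, $f_k(gx)>0$ for some $g$. Then $f_k(ghx)=0$, so $x\notin\operatorname{Fix}_{f_k}(h)$.

By compactness, some probe $f=(f_1,\dots,f_n)\prec U$ has $\operatorname{Fix}_f(h)=\emptyset$. Thus every $h\neq e$ is detectable, and Proposition 4.3 applies. ∎

**Proof of Corollary D.** For (1), URPC gives an embedding by [N2, Theorem A], and genericity by [GuL, Theorem A].

For (2), a free action has the small boundary property exactly when it has URP and mean dimension zero [N2, Theorem 1.3]. It is almost finite exactly when it has the small boundary property and comparison [KS, Theorem 6.1].

The conclusions of (3) hold for all free minimal actions with URPC, by theorems of Niu and Li–Niu; see [N2, Theorem 1.3].

For (4), the product $X\times\mathcal M(X)$ is free. It has URPC, since URPC passes to extensions [N2]. If $h_{\rm top}(X)=0$, both factors have mean dimension zero, by [LW] and [SZ]. So does their product, and it embeds in $[0,1]^G$ by [N2, Theorem A]. If $h_{\rm top}(X)>0$, the Main Theorem of [SZ] gives
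$$\operatorname{mdim}(X\times\mathcal M(X))\ge\operatorname{mdim}(\mathcal M(X))=\infty,$$
which rules out every cubical shift. ∎

**The examples.** Finitely generated groups of subexponential growth satisfy hypothesis (2) of Theorem A. The other listed groups satisfy hypothesis (1).

*Virtually solvable groups.* Let $H$ be the last infinite term in the derived series of a solvable normal subgroup of finite index. Then $H'$ is finite. Its centralizer in $H$ is normal, has finite index, and is nilpotent. A maximal abelian normal subgroup of an infinite nilpotent group is self-centralizing, hence infinite. This gives an infinite abelian subnormal subgroup.

*FC groups.* Choose distinct elements $g_1,g_2,\dots$, each centralizing the conjugacy classes of its predecessors. This is possible because those centralizers have finite index. The normal closures of the odd terms and of the even terms are infinite and commute.

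*Products, wreath products and weakly branch groups.* Each has a normal subgroup that is a direct product of two infinite groups. These are, respectively, the whole group, the base group, and the rigid stabilizer of the first level.
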